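\documentclass[10pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\weight}{\operatorname{weight}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{fact}[lemma]{Fact}
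\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title{Dual complexes in wild extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a complete discretely valued field with algebraically closed residue field of characteristic $p>0$, and let $\Delta$ be the dual complex of a strict normal crossings model of a proper variety $X/K$. We prove that for every algebraic extension $L/K$, however wildly ramified, the Berkovich space of $X_L$ deformation retracts onto the preimage of $\Delta$. There is no restriction on the dimension, the multiplicities, or the characteristic of $K$. The same holds for every \'etale Galois cover whose group has a normal Sylow $p$-subgroup, which extends a theorem of Raynaud from curves to all dimensions.

It follows that wild ramification can change the homotopy type only if $p$ divides all the multiplicities on some maximal simplex of $\Delta$. Over a local field, a Jordan block of size $i+1$ in the monodromy on $H^i$ forces $i+1$ components of the special fibre to meet. We show that the corresponding bound for smaller blocks, which holds in the tame case, fails in the wild case.
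\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $K$ is a complete discretely valued field with uniformiser $\pi$, whose residue field $k$ is algebraically closed of characteristic $p>0$. Let $X/K$ be a proper variety with a proper regular model $\X/O_K$ whose special fibre $\sum m_iE_i$ has strict normal crossings (snc). The dual complex $\Delta$ of the special fibre embeds in the Berkovich space $X^\an$ as the \emph{skeleton} of $\X$. For a curve, it is the dual graph of the reduction type. If $L/K$ is algebraic, we write $\Delta_L\subset X_L^\an$ for the preimage of $\Delta$.

When $L/K$ is tame, the normalised base change of $\X$ has toric singularities, and the dual complex of a toric resolution is a subdivision of $\Delta_L$. So the new dual complex is a branched cover of the old one. For curves, this underlies the work of Halle and Nicaise \cite{HN} and of Mart\'inez-Mar\'in \cite{MM}, who determines the combinatorially possible covers and deduces a formula for the toric rank after tame base change.

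When $L/K$ is wild, the normalised base change can have complicated singularities, even above smooth points of the reduced special fibre. Their resolutions are not governed by $\Delta$. Our main result says that they nevertheless create no topology away from $\Delta$.

\begin{thm}[Theorem \ref{thm:basechange}]\label{A}
For every algebraic extension $L/K$, the space $\Delta_L$ is a strong deformation retract of $X_L^\an$. The retractions can be chosen compatibly for all $L$, and Galois equivariant.
\end{thm}

No model of $X_L$ is assumed to exist. If an snc model does exist, its dual complex is homotopy equivalent to $\Delta_L$, by the theorem applied over $L$. The cover $\Delta_L\to\Delta$ is constrained by the multiplicities just as in the tame case: the number of points of $\Delta_{\bar K}$ above any point of a simplex divides the \emph{weight} of that simplex, a gcd of multiplicities (Proposition \ref{prop:sheets}). This gives the following.

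\begin{cor}[Corollary \ref{cor:tame}]\label{B}
Suppose that every maximal simplex of $\Delta$ has a vertex of multiplicity prime to $p$. If $L/K$ is finite with maximal tame subextension $K(n)$, then $X_L^\an\to X_{K(n)}^\an$ is a homotopy equivalence. If the multiplicities on each maximal simplex have gcd $1$, then $X_{\bar K}^\an$ is homotopy equivalent to $\Delta$.
\end{cor}

These hypotheses allow $X$ to be wildly ramified. For instance, they hold for Kodaira type IV when $p=3$.

Next, let $N$ be the monodromy operator on $H^i(X_{\bar K},\QQ_\ell)$, where $\ell\ne p$. If the multiplicities are prime to $p$ and at most $r$ components pass through any point, then $N^r=0$. This is the geometric form of Grothendieck's monodromy theorem \cite{SGA7,RZ,Nak}. In the wild case, the bound survives for Jordan blocks of the largest possible size, and it already fails for the next size.

\begin{thm}[Theorem \ref{thm:monodromy}, Proposition \ref{prop:jordan}]\label{C}
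Suppose that $X$ is smooth and is defined over a local field $K_0$, with $K=\widehat{K_0^{\rm nr}}$.
\begin{enumerate}
\item The weight zero part of $H^i(X_{\bar K},\QQ_\ell)$ is $H^i(\Delta_{\bar K},\QQ_\ell)$. If no $i+1$ components of $\X_k$ have a common point, then it vanishes, and $N^i=0$ on $H^i(X_{\bar K},\QQ_\ell)$.
\item For every odd $p$ and every $d\ge2$, there is such an $X$ of dimension $d$ for which no three components meet, but $N^{d-1}\neq0$ on $H^d(X_{\bar K},\QQ_\ell)$.
\end{enumerate}
\end{thm}

The only property of $\operatorname{Gal}(L/K)$ that we use is that its Sylow $p$-subgroup is normal. In the following statement $\X$ need not be proper, and $\X_\eta$ is the generic fibre of its formal completion.

\begin{thm}[Theorem \ref{thm:covers}]\label{D}
Let $G$ be a finite group with a normal Sylow $p$-subgroup, and let $q:Y\to\X_\eta$ be an \'etale $G$-torsor. Then $Y$ has a $G$-equivariant strong deformation retraction onto $q^{-1}(\Delta)$.
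\end{thm}

For $K=k((\pi))$, this fails for every other finite group (Proposition \ref{prop:groups}). Raynaud \cite{Ray90} proved that an \'etale $p$-group cover of a curve with good reduction has tree-like stable reduction. Theorem \ref{D} gives this result in every dimension (Corollary \ref{cor:raynaud}).

\begin{remark}
We do not claim that the reduction type always determines $\Delta_L$. It does not, even for curves in tame extensions \cite{MM}. Nor does $\Delta_L$ need to contain the skeleton of a semistable model: the theorem only concerns the homotopy type.
\end{remark}

\subsection{Methodology and relation to the literature}

Retractions onto skeleta were constructed by Berkovich for polystable models \cite{Ber99} and by Thuillier for toroidal embeddings over a perfect field \cite{Thu}; see \cite{NX} for snc models in equal characteristic zero. The skeleton of a general snc model is defined in \cite{MN}. Hrushovski and Loeser \cite{HL} give equivariant retractions of quasi-projective varieties onto some polyhedron, but do not relate it to a given model. Wild base change of curves is studied in \cite{Lor10,Lor14,OW,Wae2}. Waeterschoot \cite{Wae1} proves in any dimension that finite covers of toroidal models induce harmonic maps of skeleta. The closest result to ours that we know is Raynaud's theorem, and Lemma \ref{lem:polydisc} below is a version of his argument.

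As in \cite{Ber99,Thu}, we move a point $x$ to the Gauss point $x_\tau$ of a polydisc of radius $\tau$ around it. The difficulty is that $\X$ need not be log smooth over $O_K$, so polydiscs over $K$ do not reach the skeleton. We therefore use polydiscs of dimension $\dim X+1$, on which the uniformiser moves too. In mixed characteristic this means that $p$ must move, and we achieve this by varying the untilt of a fixed perfectoid polydisc. Treating $p$ as a variable in a homotopy is an idea of Kedlaya \cite{Ked}, and the notion of closeness that makes our construction canonical is modelled on close local fields \cite{Del}.

A connected Galois cover of a polydisc whose group has a normal Sylow $p$-subgroup has only one point above the Gauss point. We deduce that the number of points of $Y$ above $x_\tau$ does not increase with $\tau$. Thus sheets can merge along the flow but never split, and the flow lifts uniquely.

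\subsection{Outline}
Section \ref{sec:prelim} collects what we need on skeleta and untilts. Section \ref{sec:flow} constructs the flow. In Section \ref{sec:main} we lift it to covers and prove the main results. Section \ref{sec:examples} contains examples, including those showing that the results are sharp.

\subsection*{Notation}
For $p\nmid n$, we write $K(n)=K(\pi^{1/n})$. If $L/K$ is infinite, base change to $L$ means base change to its completion. The completed residue field at a point $x$ is $\HH(x)$. Cohomology of a topological space is sheaf cohomology. The letter $\Omega$ denotes a complete, algebraically closed, non-trivially valued field containing $k$, with residue field $\tilde\Omega$. We write $\DD^r$ for the closed unit polydisc over $\Omega$, and $\eta$ for its Gauss point.

\section{Preliminaries}\label{sec:prelim}

\subsection{Models and skeleta}\label{sec:skeleta}

From now on, an \emph{snc model} is a regular, flat, separated $O_K$-scheme $\X$ of finite type and pure relative dimension $d$, whose special fibre $\sum m_iE_i$ has strict normal crossings. The space $\X_\eta$ is compact Hausdorff, and equals $X^\an$ if $\X$ is proper with generic fibre $X$. Each point of $\X_\eta$ has a \emph{centre} in $\X_k$.

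A \emph{stratum} is a connected component $Z$ of $\bigcap_{i\in J}E_i$, for some $J\ne\emptyset$. We recall the following from \cite[\S2.4, \S3.1]{MN}. Choose local equations $z_i$ for the $E_i$, $i\in J$, at the generic point of $Z$. Given $0<r_i<1$ with $\prod r_i^{m_i}=|\pi|$, there is a \emph{monomial point} of $\X_\eta$, centred at this generic point, at which $|z_i|=r_i$. The graded ring of $\OO_{\X,Z}$ for this valuation is the polynomial ring $k(Z)[z_i:i\in J]$. These points form an open simplex $\sigma_Z$, and $\Delta=\bigcup_Z\sigma_Z$. There is a continuous retraction $\rho:\X_\eta\to\Delta$. It sends $x$ to the monomial point given by the smallest stratum containing the centre of $x$ and by $r_i=|z_i(x)|$.

\begin{lemma}\label{lem:expansion}
Let $x\in\X_\eta$ have centre $P$, and let $Z$ be the smallest stratum containing $P$. Take the $z_i$, $i\in J$, to be local equations at $P$. Let $0\neq g\in\OO_{\X,P}$ and $\lambda=|g(\rho(x))|$. Then $g$ is a finite sum
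\[
g=\sum_{\beta\in\NN^J} g_\beta z^\beta,\qquad g_\beta\in\OO_{\X,P},\quad |z^\beta(x)|\le\lambda,
\]
in which some term has $|z^\beta(x)|=\lambda$ and $g_\beta|_Z\ne0$. In particular $|g(x)|\le\lambda$.
\end{lemma}
\begin{proof}
Start with $g=g\cdot z^0$. If all the coefficients of the largest monomials vanish on $Z$, they lie in $(z_i:i\in J)$, and we can rewrite the sum using strictly smaller monomials. This stops by Krull's intersection theorem. The largest monomials then have absolute value $\lambda$, by the description of the graded ring.
\end{proof}

\subsection{Charts}

Put $(\Lambda,\varpi)=(W(k),p)$ if $\operatorname{char}K=0$, and $(\Lambda,\varpi)=(k[[\pi]],\pi)$ if $\operatorname{char}K=p$. In both cases $O_K$ is finite over $\Lambda$.

\begin{defn}
A \emph{chart} is an open subscheme $U=\Spec A\subset\X$ together with a presentation
\[
A=B/(\varpi-uz^\nu),
\]
where $B$ is \'etale over $\Lambda[z_0,\dots,z_d]$, $u\in B^\times$, $\nu\in\NN^{d+1}$, and $z_i\in B^\times$ whenever $\nu_i=0$.
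\end{defn}

Principal open subsets of charts are charts. The $z_i$ that vanish at a point of $U_k$ are local equations for the components through that point.

\begin{lemma}
Finitely many charts cover $\X_k$.
\end{lemma}
\begin{proof}
At a closed point $P\in\X_k$, choose a regular system of parameters $z_0,\dots,z_r,z_{r+1}-1,\dots,z_d-1$, where $z_0,\dots,z_r$ define the components through $P$. The map to $\mathbb A^{d+1}_\Lambda$ given by $z$ is unramified at $P$. Near $P$ it therefore factors as a closed immersion into an \'etale $\mathbb A^{d+1}_\Lambda$-scheme $\Spec B$ \cite[18.4.7]{EGA}. Write $\varpi=uz^\nu$ in $\OO_{\X,P}$, with $\nu_i=0$ for $i>r$, and lift the unit $u$ to $B$ after shrinking. Then $B/(\varpi-uz^\nu)$ is regular of dimension $d+1$ at $P$, and its local ring surjects onto $\OO_{\X,P}$. So the two schemes agree near $P$.
\end{proof}

\subsection{Untilts}

A \emph{test ring} is the ring $S$ of power-bounded elements in a perfectoid Tate $k$-algebra. We will use the rings $O_\Omega$, products of these, and perfect Tate algebras $S\langle T^{1/p^\infty}\rangle$ over such rings. Put
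\[
\WW(S)=W(S)\ \text{ if }\operatorname{char}K=0,\qquad \WW(S)=S[[\pi]]\ \text{ if }\operatorname{char}K=p.
\]
This is a $\Lambda$-algebra. Let $[s]\in\WW(S)$ be the Teichm\"uller lift of $s\in S$, or the constant series $s$ in the second case. We give $\WW(S)$ the $(\varpi,[a])$-adic topology, for any pseudo-uniformiser $a\in S$. It is complete.

We call $\xi\in\WW(S)$ \emph{primitive} if $\xi=\varpi-[a]v$, with $a$ a pseudo-uniformiser and $v$ a unit. Put $S_\xi=\WW(S)/\xi$, and let $s^\sharp\in S_\xi$ be the image of $[s]$. Note that $S_\xi/\varpi=S/a$. Let $\M(S)$ be the compact space of continuous multiplicative seminorms on $S[1/a]$, normalised by $|a|=|\varpi|$. When working over $O_\Omega$, we only use primitive elements with $a\in O_\Omega$ and $|a|=|\varpi|$.

If one primitive element divides another, then they generate the same ideal. Indeed, both map to the non-zero-divisor $\varpi$ of $\WW(S/\sqrt{aS})$, so their quotient maps to $1$ and is a unit.

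\begin{fact}[{\cite[Theorems 3.3.7, 3.6.5, 3.6.21]{KL}, \cite[\S6.2, \S7.4]{SW}}]\label{fact:tilt}
\mbox{}
\begin{enumerate}
\item The ring $S_\xi$ is the ring of power-bounded elements of a perfectoid ring with tilt $S[1/a]$. The Berkovich spectrum of $S_\xi[1/\varpi]$ is homeomorphic to $\M(S)$, with $|s^\sharp(y)|=|s(y)|$.
\item Tilting is an equivalence between finite \'etale algebras over $S_\xi[1/\varpi]$ and over $S[1/a]$, and corresponding algebras have homeomorphic spectra. These identifications are functorial.
\item The ring $(O_\Omega)_\xi$ is the valuation ring of a complete algebraically closed field $F$, and $\sharp:O_\Omega\to O_F$ is surjective. Every complete algebraically closed extension $F$ of $K$ arises in this way from its tilt, functorially in $F$.
\end{enumerate}
\end{fact}

In characteristic $p$ these statements are elementary, since $S\to S_\xi$ is an isomorphism by Weierstrass division.

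For $S=O_\Omega\langle T_1^{1/p^\infty},\dots,T_r^{1/p^\infty}\rangle$ we have $\M(S)=\DD^r$. Completed perfection does not change finite \'etale covers or their spectra \cite[\S3.1]{KL}, so we regard a cover of $S[1/a]$ as a cover of the usual polydisc.

\begin{lemma}\label{lem:gauss}
For this $S$ and for $g\in S_\xi$, we have $|g(\eta)|=\max_{t\in O_\Omega^r}|g(t)|$. If $g\equiv s^\sharp \bmod\varpi$ and $|s(\eta)|>|\varpi|$, then $|g(\eta)|=|s(\eta)|$.
\end{lemma}
\begin{proof}
If $g\equiv s^\sharp$, then $\max(|g|,|\varpi|)=\max(|s|,|\varpi|)$ at every point. This gives the second claim. For the first, we may divide a non-zero $g$ by a power of $\varpi$ and assume $g\notin\varpi S_\xi$. Then $|s(\eta)|>|\varpi|$, and the claim follows from the corresponding property of $s$.
\end{proof}

\section{The flow towards the skeleton}\label{sec:flow}

\subsection{Frames}

Fix a chart $U=\Spec A$, with $A=B/(\varpi-uz^\nu)$. We will often use the following consequence of \'etaleness. Two $\Lambda$-algebra maps out of $B$ are equal if they agree on the $z_i$ and agree modulo an ideal contained in the Jacobson radical of the target.

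\begin{defn}
A \emph{frame} over a test ring $S$ is a $\Lambda$-algebra map $\phi:B\to\WW(S)$ such that $\phi(z_i)=[a_i]v_i$, where the $v_i$ are units and $\prod a_i^{\nu_i}$ is a pseudo-uniformiser of $S$.
\end{defn}

For a frame $\phi$, the element $\xi_\phi=\phi(\varpi-uz^\nu)$ is primitive. Hence $\phi$ induces a map $A\to S_{\xi_\phi}$, and by Fact \ref{fact:tilt} a continuous map
\[
f_\phi:\M(S)\longrightarrow U_\eta\subset\X_\eta.
\]

Frames can be translated. By \'etaleness, $z_i\mapsto z_i(1+\eps_i)$ extends uniquely to a Taylor homomorphism $B\to B[[\eps_0,\dots,\eps_d]]$, $b\mapsto\sum_\gamma\partial_\gamma(b)\eps^\gamma$, with $\partial_0=\mathrm{id}$. If $h=(h_0,\dots,h_d)$ is a tuple of topologically nilpotent elements of $\WW(S)$, put
\[
\phi_h(b)=\sum_\gamma\phi(\partial_\gamma b)h^\gamma .
\]
This is the unique frame with $\phi_h(z_i)=\phi(z_i)(1+h_i)$ and $\phi_h\equiv\phi\bmod (h_0,\dots,h_d)$. We have $(\phi_h)_{h'}=\phi_{h''}$, where $1+h_i''=(1+h_i)(1+h_i')$.

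A \emph{geometric point} $\bx$ over $\Omega$ consists of an ideal $(\xi)\subset\WW(O_\Omega)$ generated by a primitive element, with quotient $O_F$, and a $\Lambda$-morphism $\Spec O_F\to\X$. It determines a point $x\in\X_\eta$, and every $x$ arises in this way.

A frame over $O_\Omega$ defines a geometric point. Conversely, every geometric point $\bx$ centred in $U$ has a frame with $\phi(z_i)=[a_i]$. To see this, choose $a_i$ with $a_i^\sharp=z_i(\bx)$, and lift $B\to O_F$ to the $\xi$-adically complete ring $\WW(O_\Omega)$ by \'etaleness. The primitive element $\xi_\phi$ then lies in $(\xi)$, so it generates this ideal.

\begin{defn}\label{def:flow}
Let $x\in U_\eta$ and $0\le\tau<1$. Choose a geometric point $\bx$ above $x$, over a field $\Omega$ containing an element $c$ with $|c|=\tau$, and choose a frame $\phi$ for $\bx$. Write $[cT]=([cT_0],\dots,[cT_d])$, so that $\phi_{[cT]}$ is a frame over $O_\Omega\langle T^{1/p^\infty}\rangle$. We define
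\[
x_\tau=f_{\phi_{[cT]}}(\eta),\qquad x_1=\rho(x).
\]
\end{defn}

Clearly $x_0=x$. For $\tau<1$, the points $x_\tau$ and $x$ have the same centre and the same values of the $|z_i|$. Hence $\rho(x_\tau)=\rho(x)$.

\subsection{Independence of choices}

\begin{defn}
Let $c\in\Omega$ with $|c|<1$. Two geometric points $\bx,\bx'$ over $\Omega$, with ideals $(\xi),(\xi')$, are \emph{$c$-close} if the following hold.
\begin{enumerate}[(i)]
\item The ideals $(\xi,[c])$ and $(\xi',[c])$ are equal. We write $\bar O$ for the quotient of $\WW(O_\Omega)$ by this ideal.
\item The two induced morphisms $\Spec\bar O\to\X$ are equal.
\item For a local equation $z$ of any component through the common centre, there is $a\in\Omega^\times$ such that $z(\bx)/a^\sharp$ and $z(\bx')/a^\sharp$ are units with the same image in $\bar O$. Here $\sharp$ is taken in the respective untilts.
\end{enumerate}
\end{defn}

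Given (i) and (ii), condition (iii) is unchanged if $z$ or $a$ is multiplied by a unit. So $c$-closeness is an equivalence relation, and it does not refer to a chart. It implies $c'$-closeness whenever $|c|\le|c'|<1$.

\begin{lemma}\label{lem:close}
Let $\phi$ be a frame for $\bx$. The geometric points that are $c$-close to $\bx$ are exactly those defined by the frames $\phi_{[ct]}$, for $t\in O_\Omega^{d+1}$.
\end{lemma}
\begin{proof}
We have $\phi_{[ct]}\equiv\phi\bmod[c]$ and $\phi_{[ct]}(z_i)=[a_i]v_i(1+[ct_i])$. This gives (i)--(iii).

Conversely, let $\bx'$ be $c$-close to $\bx$, and let $\theta':\WW(O_\Omega)\to O_{F'}$ be its quotient map. By (ii), the two maps $\theta'\phi$ and $\bx'$ from $B$ to $O_{F'}$ agree modulo $c^\sharp$. By (iii), or by (ii) if $z_i$ is a unit at the centre, we have $z_i(\bx')/a_i^\sharp\equiv\theta'(v_i)\bmod c^\sharp$. Since $\sharp$ is surjective, there are $t_i\in O_\Omega$ with
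\[
z_i(\bx')=\theta'\phi(z_i)\,(1+c^\sharp t_i^\sharp).
\]
Now $\theta'\phi_{[ct]}$ and $\bx'$ agree on the $z_i$ and modulo $c^\sharp$, so they are equal. In particular, the primitive element of $\phi_{[ct]}$ lies in $\ker\theta'$, and so generates it.
\end{proof}

\begin{prop}\label{prop:welldefined}
The point $x_\tau$ depends only on $x$ and $\tau$. For $\sigma\le\tau$ we have $(x_\sigma)_\tau=x_\tau$, and for $g\in A$ we have
\[
|g(x)|\le|g(x_\sigma)|\le|g(x_\tau)|\le|g(\rho(x))|.
\]
In particular, $x_\tau=x$ if $x\in\Delta$.
\end{prop}
\begin{proof}
Let $\tau<1$. Lemmas \ref{lem:gauss} and \ref{lem:close} give
\begin{equation}\label{eq:max}
|g(x_\tau)|=\max\{|g(\bx')|:\bx'\text{ is $c$-close to }\bx\}\qquad(g\in A).
\end{equation}
So $x_\tau$ does not depend on $\phi$ or $c$. Shrinking the chart to a principal open neighbourhood of the centre does not change $x_\tau$. Two charts have a common such neighbourhood, so \eqref{eq:max} also gives independence of the chart. Enlarging $\Omega$ does not change $x_\tau$, since the Gauss point maps to the Gauss point. Finally, any two complete algebraically closed extensions of $\HH(x)$ embed in a third, so $x_\tau$ does not depend on $\bx$.

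For $\sigma\le\tau<1$, enlarge $\Omega$ so that the Gauss point used to define $x_\sigma$ lifts to a rational point. Then $x_\sigma$ is represented by a geometric point that is $c$-close to $\bx$. The two points have the same class under $c$-closeness, so $(x_\sigma)_\tau=x_\tau$ by \eqref{eq:max}. The first two inequalities also follow from \eqref{eq:max}. The last inequality and the case $\tau=1$ follow from $\rho(x_\tau)=\rho(x)$ and Lemma \ref{lem:expansion}.
\end{proof}

\subsection{Continuity}

\begin{prop}\label{prop:flow}
The map $H:\X_\eta\times[0,1]\to\X_\eta$, $H(x,\tau)=x_\tau$, is a strong deformation retraction onto $\Delta$.
\end{prop}
\begin{proof}
Only continuity remains to be shown. The sets $U_\eta$, for finitely many charts $U$, form a closed cover stable under $H$. So we may work in one chart.

\textbf{Step 1:} $H$ is continuous on $I=U_\eta\times[0,\tau_0]$, for each $\tau_0<1$.

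We use the standard device of a product of points. For each $j\in I$, choose $(\Omega_j,\phi_j,c_j)$ as in Definition \ref{def:flow}. Put $S=\prod_jO_{\Omega_j}$. Then $\phi=(\phi_j)$ is a frame over $S$, and $c=(c_j)$ is topologically nilpotent. Let
\[
\gamma:\M(S)\to\M(S\langle T^{1/p^\infty}\rangle),\qquad \Big|\Big(\sum s_\beta T^\beta\Big)(\gamma(y))\Big|=\max_\beta|s_\beta(y)|,
\]
be the Gauss section, which is continuous. Specialising $\phi$ to a completed algebraic closure of $\HH(y)$ and applying Proposition \ref{prop:welldefined}, we get
\[
H\big(f_\phi(y),|c(y)|\big)=f_{\phi_{[cT]}}(\gamma(y)).
\]
The right-hand side is continuous in $y$. The map $y\mapsto(f_\phi(y),|c(y)|)$ is a continuous surjection $\M(S)\to I$ of compact Hausdorff spaces, hence a quotient map. So $H$ is continuous on $I$.

\textbf{Step 2:} for $g\in A$ and $x\in U_\eta$, the value $|g(x_\tau)|$ tends to $\lambda=|g(\rho(x))|$ as $\tau\to1$.

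We may assume $\lambda\ne0$. Shrink the chart so that the expansion of Lemma \ref{lem:expansion} holds in $A$, and lift the $g_\beta$ to $B$. Choose $\Omega$ with value group $\mathbb R_{>0}$, a frame with $\phi(z_i)=[a_i]$, and $e\in\Omega$ with $|e|=\lambda$. Put
\[
P(\eps)=\sum_\beta[a^\beta/e]\,(1+\eps)^\beta\sum_\gamma\phi(\partial_\gamma g_\beta)\eps^\gamma\ \in\ \WW(O_\Omega)[[\eps]],
\]
and let $P_0\in O_\Omega[[\eps]]$ be its reduction modulo $\varpi$. The frame $\phi_{[cT]}$ sends $g$ to the class of $[e]P([cT])$. By Lemma \ref{lem:gauss},
\begin{equation}\label{eq:P0}
|g(x_\tau)|=\lambda\,|P_0(cT)(\eta)|\qquad\text{whenever }|P_0(cT)(\eta)|>|\varpi|.
\end{equation}
The image of $P_0$ in $\tilde\Omega[[\eps]]$ is
\[
\sum_{|a^\beta|=\lambda}\widetilde{(a^\beta/e)}\,(1+\eps)^\beta\,G_\beta,
\]
where $G_\beta$ is the image of $g_\beta$ under the map $B\to\tilde\Omega[[\eps]]$ with $z_i\mapsto\tilde a_i(1+\eps_i)$. Here $\tilde a_i=0$ exactly when $i\in J$. Thus $G_\beta$ is the Taylor expansion of $g_\beta|_Z$ in the \'etale coordinates $z_i$, $i\notin J$. It involves only the $\eps_i$ with $i\notin J$. It is non-zero if $g_\beta|_Z\ne0$, because $Z$ is smooth and geometrically irreducible.

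The polynomials $(1+\eps)^\beta$, for $\beta\in\NN^J$, are linearly independent over $\tilde\Omega[[\eps_i:i\notin J]]$. So some coefficient of $P_0$, of degree $s$ say, is a unit. Then $|P_0(cT)(\eta)|\ge\tau^s$, and the claim follows from \eqref{eq:P0}.

\textbf{Step 3:} continuity at $\tau=1$.

The continuous functions $x\mapsto|g(x_\tau)|$ on the compact space $U_\eta$ increase to the continuous function $|g(\rho(x))|$. By Dini's theorem the convergence is uniform. Since the functions $|g|$, for $g\in A$, define the topology of $U_\eta$, this finishes the proof.
\end{proof}

\section{Main results}\label{sec:main}

In Sections \ref{sec:polydisc} and \ref{sec:monotone}, $G$ is a finite group with a normal Sylow $p$-subgroup.

\subsection{Results on covers of polydiscs}\label{sec:polydisc}

\begin{lemma}\label{lem:polydisc}
Let $V\to\DD^r$ be an \'etale $G$-torsor. Then each connected component of $V$ has exactly one point above the Gauss point $\eta$.
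\end{lemma}
\begin{proof}
Suppose first that $p\nmid|G|$. We show by induction on $r$ that $V$ is trivial. For $r=1$ this is \cite[Theorem 6.3.2]{Ber93}. In general, write $T'=(T_1,\dots,T_{r-1})$. The torsor is trivial on $T_r=0$, so by \'etaleness it has a formal section $\OO(V)\to\Omega\langle T'\rangle[[T_r]]$. Let $\Omega'$ be a completed algebraic closure of the residue field at the Gauss point of $\DD^{r-1}$. By the case $r=1$ over $\Omega'$, the formal section takes values in $\Omega'\langle T_r\rangle$. Since $\Omega\langle T'\rangle\to\Omega'$ is an isometry, it takes values in $\Omega\langle T\rangle$. So $V$ is trivial.

For general $G$, we may replace $V$ by a connected component and $G$ by its stabiliser. The first paragraph, applied to the quotient of $V$ by the Sylow $p$-subgroup, shows that $G$ is now a $p$-group. Suppose there is more than one point above $\eta$. The stabiliser of such a point is a proper subgroup, so it lies in a normal subgroup $G'$ of index $p$. Then $V/G'$ is a connected $\ZZ/p\ZZ$-torsor that splits over $\HH(\eta)$.

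This torsor has an equation $w^p-w=g$ with $g\in\Omega\langle T\rangle$. Without changing the torsor, we may discard constants and series of norm less than $1$, and replace $eT^{p\beta}$ by $e^{1/p}T^\beta$. Hence we may assume that $g$ is a polynomial with no monomial of the form $T^{p\beta}$. As the torsor is connected, $|g(\eta)|\ge1$.

Let $w\in\HH(\eta)$ be a solution. If $|g(\eta)|>1$, then a rescaling of $g$ reduces to a non-zero $p$th power in $\tilde\Omega(T)$. If $|g(\eta)|=1$, then $\tilde w$ is integral over $\tilde\Omega[T]$, so it is a non-constant polynomial, and the top degree part of $\tilde g$ is a $p$th power. Both cases contradict the form of $g$.
\end{proof}

\subsection{The number of sheets along the flow}\label{sec:monotone}

Let $q:Y\to\X_\eta$ be an \'etale $G$-torsor, and put $n(x)=\#q^{-1}(x)$.

\begin{prop}\label{prop:monotone}
For $x\in\X_\eta$ and $\tau<1$, there is a $G$-equivariant map $q^{-1}(x)\to q^{-1}(x_\tau)$. In particular, $n(x_\tau)\le n(x)$.
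\end{prop}
\begin{proof}
Fix a chart containing the centre of $x$. Given a frame $\psi$ over $S=O_\Omega\langle T_1^{1/p^\infty},\dots,T_r^{1/p^\infty}\rangle$, we can pull $Y$ back to $S_{\xi_\psi}[1/\varpi]$ and tilt. By Fact \ref{fact:tilt}, this gives a $G$-torsor $V_\psi\to\DD^r$ and a continuous equivariant map $V_\psi\to Y$ covering $f_\psi$. The construction commutes with specialising variables and with enlarging $\Omega$.

Let $y\in q^{-1}(x)$. Choose $\bx$, $\phi$ and $c$ as in Definition \ref{def:flow}, and an $F$-point $\by$ of $Y$ lying above both $\bx$ and $y$. This is the same as a point of $V_{\phi_{[cT]}}$ above the origin that maps to $y$. By Lemma \ref{lem:polydisc}, its connected component has a unique point above $\eta$. Let $y_\tau\in q^{-1}(x_\tau)$ be the image of that point. The construction is equivariant in $\by$, so it suffices to show that $y_\tau$ depends only on $y$.

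It is unchanged when $\Omega$ is enlarged, or when $c$ is multiplied by a unit, which only rescales the $T_i$. Any two choices of $\by$ become equal over a common extension of $\HH(y)$. So we only have to compare two frames $\phi,\phi'$ for the same $\bx$.

Put $\xi=\xi_\phi$. The elements $\phi(z_i)=[a_i]v_i$ and $\phi'(z_i)=[a_i']v_i'$ have the same non-zero image in $O_F$. Hence $|a_i|=|a_i'|$, and $\phi'(z_i)=\phi(z_i)(1+\xi b_i)$ for some $b_i\in\WW(O_\Omega)$. Thus $\phi'=\phi_{\xi b}$. Introduce one more variable $s$, and consider the frame
\[
\psi=(\phi_{[s]\xi b})_{[cT]}\qquad\text{over }O_\Omega\langle s^{1/p^\infty},T^{1/p^\infty}\rangle.
\]
It specialises to $\phi_{[cT]}$ at $s=0$ and to $\phi'_{[cT]}$ at $s=1$. We restrict $V_\psi$ to two sections of $\DD^1\times\DD^{d+1}\to\DD^1$.

On the section $T=0$ we have $\psi\equiv\phi\bmod\xi$. So its primitive element generates $(\xi)$, and the induced map $A\to O_F\langle s^{1/p^\infty}\rangle$ is the constant map $\bx$. Hence $\by$ defines a section of $V_\psi$ over $\DD^1\times\{0\}$. Let $V'$ be the connected component of $V_\psi$ containing it.

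Now let $\Gamma\cong\DD^1$ be the Gauss section, which consists of the Gauss points of the fibres. It is connected and contains the Gauss point of $\DD^{d+2}$. For any extension $\Omega'$ of $\Omega$ and any $s_0\in O_{\Omega'}$, the map $\phi_{[s_0]\xi b}$ is a frame for $\bx$. So $f_\psi(\Gamma)=\{x_\tau\}$ by Proposition \ref{prop:welldefined}.

The map $V'|_\Gamma\to\Gamma$ is a quotient by a finite group, so it is open and closed. Every non-empty open and closed subset of $V'|_\Gamma$ therefore surjects onto $\Gamma$. It then contains the point of $V'$ above the Gauss point of $\DD^{d+2}$, which is unique by Lemma \ref{lem:polydisc}. Thus $V'|_\Gamma$ is connected, and its map to the finite set $q^{-1}(x_\tau)$ is constant. The points that define $y_\tau$ for $\phi$ and for $\phi'$ both lie in $V'|_\Gamma$, so they have the same image.

The last assertion holds because $G$ acts transitively on $q^{-1}(x_\tau)$.
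\end{proof}

\subsection{Lifting the flow}

The next lemma is a variant of Palais' covering homotopy theorem \cite{Pal} in which stabilisers are allowed to grow.

\begin{lemma}\label{lem:lift}
Let a finite group $G$ act on a Hausdorff space $Y$, with quotient map $q:Y\to M$, and put $n(x)=\#q^{-1}(x)$. Then $n$ is lower semicontinuous. Let $H:M\times[0,1]\to M$ be a homotopy starting at the identity, such that $n(H(x,\tau))$ is non-increasing in $\tau$ for every $x$. Then $H$ lifts uniquely to a homotopy $\tilde H$ on $Y$ starting at the identity, and $\tilde H$ is equivariant.
\end{lemma}
\begin{proof}
Call an open neighbourhood $O$ of $y$ \emph{good} if it is stable under the stabiliser $G_y$ and disjoint from its other translates. Then $q^{-1}(qO)$ is a disjoint union of $n(qy)$ translates of $O$, each surjecting onto the open set $qO$. This gives semicontinuity. It also shows that if $x'\in qO$ and $n(x')\le n(qy)$, then $O$ has exactly one point $y'$ above $x'$. Such a point is fixed by $G_y$, so it has a basis of neighbourhoods $O'$ with $O'=O\cap q^{-1}(qO')$. Hence:
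\begin{itemize}
\item[$(*)$] a map $s$ with values in $O$, such that $qs$ is continuous, is continuous at every $t$ with $n(qs(t))\le n(qy)$.
\end{itemize}

We first lift a path $\delta=H(x,\cdot)$ from a given starting point. Suppose it is lifted on $[0,\tau_0]$, and let $O$ be a good neighbourhood of the endpoint. For $\tau$ slightly larger than $\tau_0$, there is exactly one point of $O$ above $\delta(\tau)$. By $(*)$, the lift extends uniquely a little beyond $\tau_0$. Suppose instead that it is lifted on $[0,\tau_0)$, and let $O$ be a good neighbourhood of a point above $\delta(\tau_0)$. By connectedness, the lift eventually stays in one translate of $O$. By $(*)$, it extends uniquely to $\tau_0$. So each path lifts uniquely. This defines $\tilde H$ and shows that it is unique and equivariant.

Suppose that $\tilde H$ is discontinuous at some $(y_0,\tau)$, and let $\tau_0$ be the infimum of these $\tau$ for fixed $y_0$. Let $O$ be a good neighbourhood of $\tilde H(y_0,\tau_0)$. Choose a neighbourhood $Q$ of $y_0$ and an interval $I\ni\tau_0$, open in $[0,1]$, such that $H(qQ\times I)\subset qO$. For each $y\in Q$, the path $\tilde H(y,I)$ lies in a single translate of $O$. For $y=y_0$, this translate is $O$.

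There is $\tau_1\in I$ such that $\tilde H(\cdot,\tau_1)$ is continuous at $y_0$: take $\tau_1<\tau_0$, or $\tau_1=0$ if $\tau_0=0$. After shrinking $Q$, we therefore have $\tilde H(Q\times I)\subset O$. By $(*)$, the map $\tilde H$ is continuous at $(y_0,\tau)$ for all $\tau\in I$ with $\tau\ge\tau_0$. This contradicts the choice of $\tau_0$.
\end{proof}

\begin{thm}\label{thm:covers}
Let $\X$ be an snc model, let $G$ be a finite group with a normal Sylow $p$-subgroup, and let $q:Y\to\X_\eta$ be an \'etale $G$-torsor. Then the flow $H$ lifts uniquely to a homotopy on $Y$ starting at the identity. The lift is a $G$-equivariant strong deformation retraction onto $q^{-1}(\Delta)$.
\end{thm}
\begin{proof}
Let $\sigma\le\tau<1$. Since $x_\tau=(x_\sigma)_\tau$, Proposition \ref{prop:monotone} gives $n(x_\tau)\le n(x_\sigma)$. By lower semicontinuity, this also holds for $\tau=1$. So Lemma \ref{lem:lift} applies to the homotopy of Proposition \ref{prop:flow}. The lift ends in $q^{-1}(\Delta)$. It fixes $q^{-1}(\Delta)$ pointwise, because the fibres of $q$ are discrete.
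\end{proof}

\subsection{Results on wild base change}

Write $\X_{\eta,L}$ for the base change of $\X_\eta$ to $L$, and $\Delta_L$ for the preimage of $\Delta$ in it.

\begin{thm}\label{thm:basechange}
For every algebraic extension $L/K$, the flow lifts to a strong deformation retraction of $\X_{\eta,L}$ onto $\Delta_L$. These lifts commute with the maps induced by all $K$-embeddings between such extensions.
\end{thm}
\begin{proof}
Suppose that $L/K$ is finite Galois. As $k$ is algebraically closed, wild inertia is a normal Sylow $p$-subgroup of $\operatorname{Gal}(L/K)$, and Theorem \ref{thm:covers} applies. The lifts are compatible by uniqueness. By equivariance, they descend to all intermediate fields. Purely inseparable extensions do not change the underlying topological space. For infinite $L/K$, the space $\X_{\eta,L}$ is the inverse limit of the spaces for the finite subextensions, and we take the limit of the homotopies.
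\end{proof}

We now describe the fibres of $\Delta_L\to\Delta$. As for curves in \cite{MM}, define the \emph{weight} of a stratum $Z$, or of its simplex, by
\[
\weight(Z)=\gcd\{m_j:E_j\cap Z\ne\emptyset\}.
\]
If $Z'\subset Z$, then $\weight(Z)$ divides $\weight(Z')$. The weight of a maximal simplex is the gcd of the multiplicities of its vertices.

Write $\pi=u\prod_{i\in J}z_i^{m_i}$ at the generic point of $Z$, and let $\bar u=u|_Z$. Let $\mu(Z)$ be the largest $n$ such that $\bar u\prod z_i^{m_i}$ is an $n$th power in the rational function field $k(Z)(z_i:i\in J)$. This does not depend on the choice of the $z_i$. The multiplicative group of this field is free modulo the divisible group $k^\times$, so the element is an $n$th power exactly when $n\mid\mu(Z)$.

\begin{prop}\label{prop:sheets}
Let $x\in\sigma_Z$, and let $K_x$ be the separable closure of $K$ in $\HH(x)$.
\begin{enumerate}
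\item The degree $[K_x:K]$ divides $\mu(Z)$, and $\mu(Z)$ divides $\weight(Z)$.
\item The field $K_x$ contains $K(\mu')$, where $\mu'$ is the prime-to-$p$ part of $\mu(Z)$.
\item For finite $L/K$, the fibre of $\Delta_L$ above $x$ is $\Spec(K_x\otimes_KL)$. In particular, $\Delta_{\bar K}$ has $[K_x:K]$ points above $x$.
\end{enumerate}
\end{prop}
\begin{proof}
By Section \ref{sec:skeleta}, taking initial forms gives a homomorphism $\HH(x)^\times\to k(Z)(z_i:i\in J)^\times$. Its kernel is the group of $1$-units, and it sends $\pi$ to $\bar u\prod z_i^{m_i}$. A subextension of $K_x/K$ of degree $n$ is totally ramified, so in it $\pi$ is an $n$th power times a $1$-unit. Hence $n\mid\mu(Z)$.

Clearly $\mu(Z)$ divides $m_i$ for $i\in J$, and $\bar u$ is a $\mu(Z)$th power in $k(Z)$. If $E_j$ meets $Z$ and $j\notin J$, choose the $z_i$ to be local equations at a point of $Z\cap E_j$. Then $\bar u$ has order $m_j$ along a prime divisor of $Z$, so $\mu(Z)\mid m_j$. This proves (1).

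It also shows that $\pi$ is a $\mu'$th power times a $1$-unit in $\HH(x)$, so (2) follows from Hensel's lemma. Finally, the fibre above $x$ is $\Spec(\HH(x)\otimes_KL)$. It maps bijectively to $\Spec(K_x\otimes_KL)$, since $K_x$ is separably closed in $\HH(x)$.
\end{proof}

\begin{cor}\label{cor:tame}
Suppose that every maximal simplex of $\Delta$ has weight prime to $p$. Let $L/K$ be finite, with maximal tame subextension $K(n)$. Then $\Delta_L\to\Delta_{K(n)}$ is a homeomorphism, and $\X_{\eta,L}\to\X_{\eta,K(n)}$ is a homotopy equivalence. If every maximal simplex has weight $1$, then $\X_{\eta,\bar K}$ is homotopy equivalent to $\Delta$.
\end{cor}
\begin{proof}
All weights are prime to $p$, so $K_x=K(\mu(Z))$ for $x\in\sigma_Z$. Both $\Delta_L$ and $\Delta_{K(n)}$ then have $\gcd(\mu(Z),n)$ points above $x$. Thus $\Delta_L\to\Delta_{K(n)}$ is a continuous bijection of compact Hausdorff spaces. If all weights are $1$, the same holds for $\Delta_{\bar K}\to\Delta$. Now apply Theorem \ref{thm:basechange}.
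\end{proof}

For a curve satisfying the first hypothesis, the toric rank over $L$ therefore equals the toric rank over $K(n)$. So the formula of \cite[Section 5.4]{MM} also computes it, whenever that formula applies over $K(n)$.

\subsection{Other consequences}

In this section $\X$ is proper, with smooth generic fibre $X$.

\begin{cor}\label{cor:vanishing}
We have $H^i(X^\an_{\bar K},\ZZ)=0$ for $i>\dim\Delta$, and likewise for any constant coefficients. In particular, if $X$ is a torsor under an abelian variety of potential toric rank $t$, then some $t+1$ components of $\X_k$ meet.
\end{cor}
\begin{proof}
The maps $q_L:\Delta_L\to\Delta$ are proper with finite fibres for finite $L/K$. By Theorem \ref{thm:basechange},
\[
H^i(X_{\bar K}^\an,\ZZ)=\varinjlim_LH^i(\Delta_L,\ZZ)=\varinjlim_LH^i(\Delta,q_{L*}\ZZ),
\]
which vanishes for $i>\dim\Delta$. Other coefficients are treated in the same way. In the case of a torsor, $X_{\bar K}^\an$ is homotopy equivalent to a real torus of dimension $t$ \cite[\S6.5]{Ber90}.
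\end{proof}

\begin{thm}\label{thm:monodromy}
Suppose that $X$ is defined over a local field $K_0$ with $K=\widehat{K_0^{\rm nr}}$. Let $\ell\ne p$, and let $W_0$ be the weight zero part of $H^i(X_{\bar K},\QQ_\ell)$.
\begin{enumerate}
\item We have $W_0\cong H^i(\Delta_{\bar K},\QQ_\ell)$ as representations of inertia.
\item If no $i+1$ components of $\X_k$ have a common point, then $W_0=0$, and $N^i=0$ on $H^i(X_{\bar K},\QQ_\ell)$.
\item Let $p^a$ be the largest power of $p$ dividing the weight of a simplex. Then wild inertia acts on $W_0$ through a group of exponent dividing $p^a$.
\end{enumerate}
\end{thm}
\begin{proof}
By a theorem of Berkovich \cite[Theorem 1.1]{Ber00}, the natural map from the cohomology of the topological space $X_{\bar K}^\an$ to \'etale cohomology identifies $H^i(X_{\bar K}^\an,\QQ_\ell)$ with $W_0$. So (1) follows from Theorem \ref{thm:basechange}.

The weights on $H^i(X_{\bar K},\QQ_\ell)$ lie in $[0,2i]$, by \cite{dJ} and \cite{RZ}, and $N$ lowers weights by $2$. So the image of $N^i$ lies in $W_0$, and (2) follows from Corollary \ref{cor:vanishing}.

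By Proposition \ref{prop:sheets}, every orbit of inertia on $\Delta_{\bar K}$ has size dividing a weight. The orbits of the normal pro-$p$ subgroup of wild inertia then have size dividing $p^a$. Hence the $p^a$th power of any of its elements acts trivially on $\Delta_{\bar K}$, which gives (3).
\end{proof}

\begin{cor}\label{cor:raynaud}
Suppose that $\X$ is smooth and proper over $O_K$. Let $Y\to X_{\bar K}$ be a connected \'etale Galois cover whose group $G$ has a normal Sylow $p$-subgroup. Then $Y^\an$ is contractible.
\end{cor}
\begin{proof}
After a finite extension of $K$, the cover comes from a $G$-torsor $Y_0\to X$. For finite Galois $L/K$, the map $(Y_0)_L\to X$ is a torsor under $G\times\operatorname{Gal}(L/K)$, and this group has a normal Sylow $p$-subgroup. Since $\Delta$ is a point, Theorem \ref{thm:covers} retracts the connected space $(Y_0)_L^\an$ onto a finite set, which must be a point. The retractions are compatible, and we pass to the limit.
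\end{proof}

\section{Examples}\label{sec:examples}

The first example applies Corollary \ref{cor:tame}. The others show that the hypothesis on weights, the hypothesis on the group, and the restriction to maximal Jordan blocks are all needed.

\subsection*{Example 1}
Consider a hypersurface $f^m=\pi g$ in $\PP^{d+1}_{O_K}$, with $d\ge1$. Assume that, modulo $\pi$, the schemes $f=0$ and $f=g=0$ are smooth of codimension $1$ and $2$. The only singularities of the model are transversal $A_{m-1}$ singularities along $\pi=f=g=0$. Resolving them attaches chains with multiplicities $m-1,\dots,1$ to the component of multiplicity $m$. So $\Delta$ is a tree whose maximal simplices have weight $1$. By Corollary \ref{cor:tame}, the space $X_{\bar K}^\an$ is contractible, also when $p\mid m$.

\subsection*{Example 2}
Let $p=2$, and let $X$ be the twist of a Tate curve by a separable quadratic extension $L/K$. It has additive reduction over $K$, so $\Delta$ is a tree, whereas $\Delta_L$ has a cycle by Theorem \ref{thm:basechange}. Thus the hypothesis of Corollary \ref{cor:tame} cannot be dropped. The reduction type here is $\mathrm I_r^*$ for some $r$. Types in this family also occur for curves with potentially good reduction when $p=2$ \cite{Lor10}, and then $\Delta_L$ is a tree for all finite $L/K$.

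\subsection*{Example 3}

\begin{prop}\label{prop:groups}
Let $K=k((\pi))$ and $\X=\Spec O_K[z]$. If $G$ has no normal Sylow $p$-subgroup, there is an \'etale $G$-torsor $q:Y\to\X_\eta$ such that the inclusion $q^{-1}(\Delta)\to Y$ is not a homotopy equivalence.
\end{prop}
\begin{proof}
Let $Q$ be the subgroup generated by the Sylow $p$-subgroups of $G$. It has no normal Sylow $p$-subgroup either. By Raynaud's solution of Abhyankar's conjecture \cite{Ray94}, there is a connected \'etale $Q$-torsor $V\to\Spec k[w]$. Let $Y'$ be its pullback to the disc $\X_\eta$ along $w=z/\pi$.

Every component of $Y'$ surjects onto the disc, and the part of $Y'$ above $|w|\le1$ has connected reduction $V$. So $Y'$ is connected. The skeleton $\Delta$ is the Gauss point, whose completed residue field contains $k((1/w))$. The stabiliser of a point above it therefore lies in an inertia group of $V$ at infinity. Such a group has a normal Sylow $p$-subgroup, so it is not $Q$. Hence $Y'$ has more than one point above $\Delta$. Let $Y$ be the $G$-torsor induced from $Y'$.
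\end{proof}

\subsection*{Example 4}

\begin{prop}\label{prop:jordan}
Let $p$ be odd, $k=\bar{\mathbb F}_p$, $K=k((\pi))$ and $d\ge2$. There is a smooth, proper, geometrically connected variety $X/K$ of dimension $d$, defined over a local field, which has a proper snc model with $\dim\Delta\le1$ and satisfies $N^{d-1}\ne0$ on $H^d(X_{\bar K},\QQ_\ell)$.
\end{prop}
\begin{proof}
\textbf{Step 1:} a pencil over $k$.

The Legendre family has singular fibres $\mathrm I_2$, $\mathrm I_2$ and $\mathrm I_2^*$. Pulling it back by automorphisms of $\PP^1_k$, we get elliptic surfaces $\mathcal E$ and $\mathcal E'$ that are smooth above $0$ and $\infty$, and have fibres $\mathrm I_2$ and $\mathrm I_2^*$ above $1$, respectively. All multiplicities are $1$ or $2$. So both surfaces are log smooth over $\PP^1_k$, with the log structure given by the union of their bad points.

The saturated fibre product of $\mathcal E'$ and $d-2$ copies of $\mathcal E$ is then log regular, and has a toroidal resolution \cite{Kato}. We obtain a smooth proper $d$-fold $Y/k$ and a map $f:Y\to\PP^1_k$ with connected fibres, smooth above $0$ and $\infty$. By the K\"unneth formula, the local monodromy of $R^{d-1}f_*\bar\QQ_\ell$ at $1$ is tame and has a Jordan block of size $d$ with eigenvalue $-1$.

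\textbf{Step 2:} the model.

Let $v$ be the coordinate on the base of $f$. Let $C$ be the projective line over $K$ with coordinate $x$, mapping to $\PP^1_K$ by
\[
x^p-\pi^{p-1}x=\pi v .
\]
Over $O_K[v^{\pm1}]$, this equation defines a scheme on which $x$ is a non-zero-divisor with zero scheme $\Spec k[v^{\pm1}]$. So that scheme is regular, and $x=0$ is its reduced special fibre. Normalise $\PP^1_{O_K}$ in $C$ and resolve above $v=0,\infty$. This gives a proper snc model $\mathcal C$ of $C$, with a map to $\PP^1_k$. Put
\[
\X=\mathcal C\times_{\PP^1_k}Y .
\]
Above $v\ne0,\infty$, the function $x$ is a non-zero-divisor on $\X$, since $f$ is flat. Its zero scheme is the smooth variety $f^{-1}(\mathbb G_m)$. Near $v=0,\infty$, the map $\X\to\mathcal C$ is smooth. Hence $\X$ is a proper snc model with no triple points. Its generic fibre $X$ is smooth, because $C\to\PP^1_K$ is \'etale away from $\infty$. It is geometrically connected, and is defined over $\mathbb F((\pi))$ for a finite field $\mathbb F$.

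\textbf{Step 3:} the monodromy.

Putting $x=\pi w$, the equation of $C$ becomes $w^p-w=\lambda v$, with $\lambda=\pi^{1-p}$. Let $\psi$ be a non-trivial character of $\mathbb F_p$. The cover $C\to\PP^1_K$ is totally ramified at $\infty$, so $H^d(X_{\bar K},\bar\QQ_\ell)$ has the direct summand
\[
H^d_c\big(\mathbb A^1_{\bar K},Rf_*\bar\QQ_\ell\otimes\mathcal L_\psi(\lambda v)\big).
\]
Let $j$ be the inclusion into $\mathbb A^1$ of the open set above which $f$ is smooth. By the decomposition theorem \cite{BBD}, the complex $Rf_*\bar\QQ_\ell$ on $\mathbb A^1_k$ has a summand $j_*\mathcal V[1-d]$, where $\mathcal V$ is an irreducible local system whose monodromy at $1$ contains the block from Step 1. This gives the summand
\[
H^1_c\big(\mathbb A^1_{\bar K},j_*\mathcal V\otimes\mathcal L_\psi(\lambda v)\big).
\]
It is the local monodromy at infinity of the Fourier transform of $j_*\mathcal V$, restricted from $k((1/\lambda))$ to $K$.

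By Laumon's stationary phase formula \cite{Lau}, \cite[\S7.4]{Katz}, a summand of this representation is a rank one twist of the local Fourier transform of $\mathcal V_1/\mathcal V_1^{I}$. Here $\mathcal V_1$ is the representation of the inertia group $I$ at $1$. The block of size $d$ survives in this quotient, since its eigenvalue is $-1$. The local Fourier transform sends a tame Jordan block to a tame Jordan block of the same size \cite[\S7.4]{Katz}. Hence $N^{d-1}\ne0$.
\end{proof}

In this example $N^d=0$ by Theorem \ref{thm:monodromy}, while the tame bound would predict $N^2=0$.

\end{document}
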